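\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Fix}{Fix}

\numberwithin{equation}{section}

\begin{document}

\title[The Conley conjecture with non-isolated fixed points]
{The Conley conjecture with non-isolated fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Hamiltonian diffeomorphism $\varphi\neq\id$ of a closed symplectically aspherical manifold has contractible periodic points of arbitrarily large minimal period, unless it fixes two disjoint heavy sets pointwise. No finiteness or regularity of the fixed point set is assumed, and the exception cannot be removed. On tori we obtain a sharp homological criterion, and in $\R^{2n}$ the periods are unbounded for every compactly supported $\varphi\neq\id$. For surfaces, results of this kind are due to Franks and Handel and to Le Calvez. The proof extends the squeezing argument for symplectically degenerate extrema from a single orbit to an arbitrary closed set of orbits.
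\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Main results}
\label{sec:main}

This paper concerns the strong form of the Conley conjecture, which asks for periodic points of arbitrarily large minimal period, for maps with an arbitrary set of fixed points.

Let $(M^{2n},\omega)$ be a closed, connected symplectic manifold which is symplectically aspherical, i.e., $\omega$ and $c_1(M)$ vanish on $\pi_2(M)$. Let $H\colon S^1\times M\to\R$ be a smooth Hamiltonian with flow $\varphi_H^t$ and time-one map $\varphi$. A point $z$ is a \emph{contractible periodic point} if, for some integer $k\geq1$, the path $\varphi_H^t(z)$, $t\in[0,k]$, is a contractible loop. Its \emph{minimal period} is the least $j\geq 1$ with $\varphi^j(z)=z$. We write $\Fix(H)$ for the compact set of points for which one can take $k=1$.

We use the notion of a \emph{heavy} set, due to Entov and Polterovich \cite{EP2} and recalled in Section~\ref{sec:spectral}. A heavy set cannot be displaced from itself by a Hamiltonian diffeomorphism. The definition involves a ground field. Throughout the paper this is $\F_p$, where $p$ is any odd prime.

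\begin{thm}
\label{thm:main}
Let $M$ and $H$ be as above and assume that $\varphi\neq\id$. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] $\varphi$ has contractible periodic points of arbitrarily large minimal period;
\item[(ii)] $\Fix(H)$ contains two disjoint compact heavy sets, each of which is a union of connected components of $\Fix(H)$.
\end{enumerate}
\end{thm}

The second alternative can often be excluded by elementary means. Call a compact connected set $C\subset M$ \emph{inessential} if all loops in some neighborhood of $C$ are contractible in $M$. If $M=T^{2n}$, let $W(C)\subset\R^{2n}$ be the image of $H_1(U;\R)\to H_1(T^{2n};\R)=\R^{2n}$ for a sufficiently small neighborhood $U$ of $C$.

\begin{cor}
\label{cor:main}
Let $\varphi\neq\id$. Then $\varphi$ has contractible periodic points of arbitrarily large minimal period in each of the following cases:
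\begin{enumerate}
\item[(a)] All connected components of $\Fix(H)$, with at most one exception, are displaceable. This holds if $\Fix(H)$ is totally disconnected, e.g., countable, or has upper box dimension less than $n$.
\item[(b)] $H$ is supported in $S^1\times Y$, where $Y$ is a compact displaceable set.
\item[(c)] $M=T^{2n}$ with a linear symplectic form, and $W(C)$ is coisotropic for at most one component $C$ of $\Fix(H)$.
\item[(d)] $M$ is K\"ahler, with non-positive sectional curvature and residually finite fundamental group, and all components of $\Fix(H)$ are inessential.
\end{enumerate}
Moreover, every compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ other than the identity has periodic points of arbitrarily large minimal period.
\end{cor}

Conley conjectured in 1984 that Hamiltonian diffeomorphisms of tori have infinitely many periodic points. Salamon and Zehnder \cite{SZ} proved this for weakly non-degenerate maps of symplectically aspherical manifolds. The degenerate case was settled by Hingston \cite{Hi} for tori and by Ginzburg \cite{Gi} for all closed symplectically aspherical manifolds. Further classes of manifolds are treated in \cite{GG1,GG2,GG3,He1,He2}, and the main step of the degenerate case has recently been extended to all closed symplectic manifolds in \cite{BSWX}.

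To find infinitely many periodic points one may assume that there are finitely many fixed points, and these works obtain large periods under that assumption. Once $\Fix(H)$ is infinite, they do not show that $\varphi$ has even one periodic point that is not fixed. Atallah and Shelukhin \cite{AS} allow finitely many isolated families of fixed points, subject to conditions on the linearized flow. For displaceable supports, the arguments of \cite{FS,Gu1,Sc,Vi} give infinitely many periodic orbits with non-zero action. Without a further hypothesis, however, all of these could be fixed points whose actions tend to zero.

In dimension two no finiteness is needed. Franks and Handel \cite{FH} proved that every non-trivial Hamiltonian diffeomorphism of a closed surface of positive genus has periodic points of arbitrarily large minimal period. Le Calvez \cite{LC} showed that contractible ones exist when the contractible fixed points lie in a disk. Their methods are specific to surfaces. Corollary~\ref{cor:main}(d) extends the smooth case of the latter statement to higher dimensions. As far as we know, for $n>1$ the question was open even when $\Fix(H)$ is a convergent sequence in $T^{2n}$, and for compactly supported maps of $\R^{2n}$.

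The next example shows that the alternative (ii) is necessary.

\begin{example}
\label{ex:sharp}
Let $M=T^{2n}$ with a linear symplectic form, and let $W\neq\R^{2n}$ be a rational coisotropic subspace. Let $H$ be the pull-back of a Morse function on the quotient of $T^{2n}$ by the subtorus tangent to $W$. The Hamiltonian vector field $X_H$ takes values in $W^\omega\subset W$ and is constant on each translate of the subtorus. Hence $\varphi_H^t(z)=z+tX_H(z)$, and the contractible periodic points are the critical points of $H$. They form finitely many tori $C$ with $W(C)=W$. So every proper rational coisotropic subspace occurs for a map violating (i), and the criterion in (c) is sharp. Taking $W$ Lagrangian, we see that the dimension bound in (a) is sharp too.

If $n\geq2$, the form and $W$ can be chosen so that $W^\omega\cap\Z^{2n}=0$, as in Zehnder's example \cite{Ze}. Then every periodic point of $\varphi$, contractible or not, is fixed. The theorem of Franks and Handel therefore does not extend verbatim to higher dimensions.
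\end{example}

Our argument is modeled on the one in Hein's paper \cite{He1}, which builds on \cite{Gi,Hi}. There one follows a Floer homology class of extremal degree through the iterations of $H$. Either this class forces new periodic orbits, or it stays at one orbit, a symplectically degenerate extremum. In the second case $H$ is squeezed against a bump function centered at that orbit, and the iterations of the bump function can be understood.

We keep this dichotomy, but we express it through actions, since local Floer homology and local normal forms are not available for an arbitrary closed set of orbits. Let $c(H)$ be the spectral invariant of the fundamental class and let $H^{(k)}$ be the $k$th iteration of $H$. The sequence $c(H^{(k)})$ is subadditive, so that
\begin{equation}
\label{eq:zeta}
\zeta(H):=\lim_{k\to\infty}\frac{c(H^{(k)})}{k}=\inf_{k\geq 1}\frac{c(H^{(k)})}{k}\leq c(H).
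\end{equation}
Denote by $\Fix_a(H)$ the set of points of $\Fix(H)$ whose orbits have action $a$.

\begin{definition}
\label{def:max}
The \emph{maximum set} of $H$ is $\Fix_{c(H)}(H)$. We call it \emph{degenerate} if $\zeta(H)=c(H)$ or, equivalently, if $c(H^{(k)})=k\,c(H)$ for all $k\geq1$.
\end{definition}

\begin{thm}[The degenerate case]
\label{thm:deg}
A degenerate maximum set is heavy.
\end{thm}

In particular, a finite maximum set is never degenerate. For isolated periodic orbits, a statement of this kind was proved by Ginzburg and G\"urel in \cite{GG3}, by way of symplectically degenerate maxima. The other half of the dichotomy is the following result, in which $\A$ denotes the action.

\begin{thm}
\label{thm:action}
For every $\sigma_0>\zeta(H)$ there are constants $C$ and $D$ with the following property. If $\sigma_0\leq\sigma<c(H)$ and $K\geq1$, then for some integer $k\in[K,CK]$ there is a contractible $k$-periodic orbit $x$ of $H$ with
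\[
\big|\A_{H^{(k)}}(x)-k\sigma\big|\leq D.
\]
In particular, every point of the interval $(\zeta(H),c(H))$ is a limit of mean actions $\A_{H^{(k)}}(x)/k$ of contractible periodic orbits.
\end{thm}

These two theorems imply the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that (i) fails. Then some iterate $\varphi^m$ fixes all contractible periodic points. By compactness, the $m$-periodic orbits of $H$ lie in finitely many free homotopy classes, and those through contractible periodic points represent elements of finite order. After replacing $m$ by a multiple, we may therefore assume that every contractible periodic point lies in $\Fix(H^{(m)})$.

The mean action does not change under iteration, so all mean actions belong to $\frac1m\Sp(H^{(m)})$, where $\Sp$ denotes the action spectrum. This set is closed and nowhere dense. By Theorem~\ref{thm:action} we have $\zeta(H)=c(H)$, and by Theorem~\ref{thm:deg} the set
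\[
F_+=\Fix_{c(H)}(H)
\]
is heavy.

The Hamiltonian $\bar H_t=-H_{1-t}$ generates $\varphi^{-1}$. Its periodic orbits are those of $H$ traversed backwards, and they have the opposite actions. The same argument for $\bar H$ shows that
\[
F_-=\Fix_{-c(\bar H)}(H)
\]
is heavy. Since $\varphi\neq\id$, we have $c(H)+c(\bar H)>0$, and so $F_+\cap F_-=\emptyset$. Finally, the action is a continuous function on $\Fix(H)$ with nowhere dense image. It is thus constant on connected components, and $F_\pm$ are unions of components.
\end{proof}

\begin{rmk}
The proof also shows that if (i) fails, then the spectral norm $\gamma(H)=c(H)+c(\bar H)$ satisfies $\gamma(H^{(k)})=k\gamma(H)$ for all $k$. A single strict inequality $\gamma(H^{(k)})<k\gamma(H)$ therefore implies (i).
\end{rmk}

\begin{rmk}
If $\Sp(H)$ is finite and $\Fix(H)$ is not heavy, then Theorem~\ref{thm:deg} alone shows that every large prime is the minimal period of a contractible periodic point. Indeed, otherwise $\Fix(H^{(k)})=\Fix(H)$ and $c(H^{(k)})/k\in\Sp(H)$ for infinitely many primes $k$. By \eqref{eq:zeta}, one of them satisfies $c(H^{(k)})=k\zeta(H)=\zeta(H^{(k)})$. The maximum set of $H^{(k)}$ is then a heavy subset of $\Fix(H)$, a contradiction. This gives a short proof of the main theorem of \cite{Gi}.
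\end{rmk}

\begin{rmk}
The vanishing of $\omega$ on $\pi_2(M)$ is essential to our argument, because it makes gaps in the action spectrum widen under iteration. We do not know whether Theorem~\ref{thm:main} holds for the Calabi--Yau and negative monotone manifolds of \cite{GG1,GG2,He2}.
\end{rmk}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes conventions and states the results from Floer theory that we use. Theorem~\ref{thm:deg} is proved in Section~\ref{sec:deg} and Theorem~\ref{thm:action} in Section~\ref{sec:action}. In Section~\ref{sec:cor} we give a criterion for a set not to be heavy and deduce Corollary~\ref{cor:main}.

\section{Preliminaries}
\label{sec:prelim}

The material in this section is known. All homology groups have coefficients in $\F_p$, and gradings play no role.

\subsection{Hamiltonian flows}
\label{sec:flows}

Our sign convention is $i_{X_H}\omega=-dH$. The Hamiltonian
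\[
(H\#G)_t=H_t+G_t\circ(\varphi_H^t)^{-1},\qquad t\in[0,1],
\]
generates the path $\varphi_H^t\circ\varphi_G^t$. Two Hamiltonians on $[0,1]\times M$ are \emph{equivalent}, written $H\sim G$, if their flows are homotopic with fixed end points through Hamiltonian paths and $\int_0^1\!\int_M H_t\,\omega^n\,dt=\int_0^1\!\int_M G_t\,\omega^n\,dt$. Every Hamiltonian is equivalent to a one-periodic one, by reparametrizing time.

The equivalence classes form a group under $\#$. The inverse of $H$ is $\bar H_t=-H_{1-t}$, and conjugation is given by
\begin{equation}
\label{eq:conj}
G\#H\#\bar G\sim H\circ(\varphi_G^1)^{-1}.
\end{equation}
For a one-periodic $H$, the $k$th iteration $H^{(k)}_t=kH_{kt}$ represents the $k$th power of $H$ in this group. We identify one-periodic orbits of $H^{(k)}$ with $k$-periodic orbits of $H$.

A compact set $Y$ is \emph{displaceable} if $\theta(Y)\cap Y=\emptyset$ for some Hamiltonian diffeomorphism $\theta$. Small compact neighborhoods of $Y$ are then displaceable as well.

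\subsection{Periodic orbits and Floer homology}
\label{sec:floer}

The action of a contractible loop $x$ bounding a disk $u$ is
\[
\A_H(x)=\int_0^1H_t(x(t))\,dt-\int_{D^2}u^*\omega .
\]
It is independent of $u$ and satisfies $\A_{H^{(k)}}(x^k)=k\A_H(x)$. The action spectrum $\Sp(H)$ is the set of actions of contractible one-periodic orbits. It is compact and nowhere dense; see \cite{Sc}.

For $a\notin\Sp(H)$, let $\HF^a(H)$ and $\HF^{(a,\infty)}(H)$ be the Floer homology groups generated by the contractible orbits with action below and above $a$, respectively. For degenerate $H$ they are defined using a small non-degenerate perturbation. For $a\in\Sp(H)$ we define $\HF^a(H)$ as the direct limit from below. These groups depend only on the equivalence class of $H$. Inclusions of complexes and the isomorphism of \cite{PSS} give maps
\[
\iota\colon\HF^a(H)\to\HF^b(H)\quad(a\leq b),\qquad r\colon\HF^a(H)\to H_*(M),
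\]
with $r\iota=r$. We use the following properties.

\begin{itemize}
\item[\textbf{(F1)}] The map $\iota$ is an isomorphism if $[a,b]\cap\Sp(H)=\emptyset$. For $a\notin\Sp(H)$, the map $r$ is an isomorphism if and only if $\HF^{(a,\infty)}(H)=0$.
\item[\textbf{(F2)}] We have $\HF^a(0)=0$ for $a\leq0$, and $r\colon\HF^a(0)\to H_*(M)$ is an isomorphism for $a>0$.
\item[\textbf{(F3)}] The pair-of-pants product
\[
*\colon\HF^a(H)\otimes\HF^b(G)\to\HF^{a+b}(H\#G)
\]
is associative, commutes with $\iota$, and is carried by $r$ to the intersection product. For $b>0$, multiplication by $[M]\in\HF^b(0)$ is the map $\iota$.
\item[\textbf{(F4)}] If $pa\notin\Sp(H^{(p)})$, then
\[
\dim\HF^{(a,\infty)}(H)\leq\dim\HF^{(pa,\infty)}(H^{(p)}).
\]
\end{itemize}
For (F1)--(F3), see \cite{KS,Sc}. Property (F4) is the Smith inequality of Shelukhin and Zhao \cite[inequality (2)]{ShZ}. It is stated there for Floer cohomology, which has the same dimension. It is our reason for working over $\F_p$.

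\subsection{Spectral invariants and heavy sets}
\label{sec:spectral}

The spectral invariant of the fundamental class is
\[
c(H)=\inf\big\{a\mid [M]\in r(\HF^a(H))\big\},
\]
and we put $\gamma(H)=c(H)+c(\bar H)$. The following properties can be found in \cite{FGS,Sc}.

\begin{itemize}
\item[\textbf{(S1)}] $c(H)\in\Sp(H)$. In particular, $c(0)=0$.
\item[\textbf{(S2)}] $\int_0^1\min(H_t-G_t)\,dt\leq c(H)-c(G)\leq\int_0^1\max(H_t-G_t)\,dt$.
\item[\textbf{(S3)}] $c(H\#G)\leq c(H)+c(G)$.
\item[\textbf{(S4)}] $c(H\circ\theta)=c(H)$ for every Hamiltonian diffeomorphism $\theta$.
\item[\textbf{(S5)}] $\gamma(H)\geq0$, and the inequality is strict if $\varphi_H^1\neq\id$.
\item[\textbf{(S6)}] For a compact displaceable set $Y$, there is a constant $e(Y)$ such that $c(H)\leq e(Y)$ for all $H$ supported in $[0,1]\times Y$.
\end{itemize}

For an autonomous Hamiltonian $f$ we have $f^{(k)}=kf$, and (S2) shows that $\zeta(f)$ is the limit of $c(\tau f)/\tau$ as the real number $\tau$ tends to infinity. Hence $\zeta$ is monotone on $C^\infty(M)$, and $\zeta(\lambda f+\mu)=\lambda\zeta(f)+\mu$ for $\lambda\geq0$ and $\mu\in\R$. This functional is the partial symplectic quasi-state of \cite{EP1}. If $f$ and $g$ have disjoint supports, then $(kf)\#(kg)=k(f+g)$, and (S3) gives
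\begin{equation}
\label{eq:disjoint}
\zeta(f+g)\leq\zeta(f)+\zeta(g).
\end{equation}

\begin{definition}[\cite{EP2}]
A non-empty compact set $X\subset M$ is \emph{heavy} if $\zeta(g)\geq\min_Xg$ for all $g\in C^\infty(M)$.
\end{definition}

Spectral invariants control the whole filtered Floer homology. This observation is due to Kislev and Shelukhin. We include its proof because we need the two action shifts separately.

\begin{prop}[\cite{KS}]
\label{prop:KS}
Let $H$ and $G$ be Hamiltonians, and let $\alpha>c(G)$ and $\beta>c(\bar G)$. Then there are linear maps
\[
\Phi\colon\HF^a(H)\to\HF^{a+\alpha}(H\#G),\qquad
\Psi\colon\HF^a(H\#G)\to\HF^{a+\beta}(H),
\]
defined for all $a\in\R$, which commute with $\iota$ and satisfy
\[
\Psi\Phi=\iota,\qquad \Phi\Psi=\iota,\qquad r\Phi=r,\qquad r\Psi=r.
\]
\end{prop}

\begin{proof}
Choose $u\in\HF^\alpha(G)$ and $v\in\HF^\beta(\bar G)$ with $r(u)=r(v)=[M]$, and set $\Phi(z)=z*u$ and $\Psi(z)=z*v$. By (S5) we have $\alpha+\beta>0$. So (F2) shows that $u*v$ and $v*u$ both equal $[M]\in\HF^{\alpha+\beta}(0)$. All assertions now follow from (F3).
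\end{proof}

\begin{cor}
\label{cor:KS}
Let $G$ be a Hamiltonian.
\begin{enumerate}
\item[(i)] If $a>c(G)$, then $r\colon\HF^a(G)\to H_*(M)$ is onto.
\item[(ii)] If $z\in\HF^a(G)$ and $r(z)=0$, then $\iota(z)=0$ in $\HF^{a+\rho}(G)$ for every $\rho>\gamma(G)$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:KS} with $H=0$. For (i), take $\alpha<a$ and note that $r\Phi=r$ is onto on $\HF^{a-\alpha}(0)$. For (ii), take $\alpha+\beta=\rho$. Then $r\Psi(z)=0$, so $\Psi(z)=0$ by (F2), and $\iota(z)=\Phi\Psi(z)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:deg}}
\label{sec:deg}

\subsection{Outline of the proof}

In \cite{Gi,He1}, the Hamiltonian is compared pointwise with a bump function. This requires the orbit to be a strict local extremum of $H$, after composing with a loop of Hamiltonian diffeomorphisms. We instead use the order defined by spectral invariants, which goes back to Viterbo \cite{Vi}: $H$ lies below $G$ if $c(H\#\bar G)\leq0$.

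Let $f$ be any bump function equal to one near the maximum set. We first show that, for small $s>0$, the Hamiltonian $H$ lies below the autonomous function
\[
H_+=c(H)-s+sf,
\]
whose maximum is $c(H)$. We then use that the order is preserved by iteration. If the maximum set is degenerate, this gives $\zeta(H_+)\geq c(H)$, that is, $\zeta(f)\geq1$.

\subsection{Comparison with a bump function}

The next proof is an instance of the standard principle that a spectral invariant cannot move continuously inside a fixed action spectrum; cf.\ \cite{Sc,Vi}.

\begin{prop}
\label{prop:bump}
Let $f\colon M\to[0,1]$ be a smooth function equal to one on an open neighborhood $V$ of $\Fix_{c(H)}(H)$, and let $G^s=H\#(-sf)$. Then
\[
c(G^s)=c(H)-s
\]
for all sufficiently small $s\geq0$.
\end{prop}

\begin{proof}
We claim that there is an $\epsilon>0$ such that
\begin{equation}
\label{eq:inV}
\Fix_a(G^s)\subset V\quad\text{whenever } 0\leq s\leq\epsilon \text{ and } |a-c(H)|\leq\epsilon.
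\end{equation}
If not, there are $s_i\to0$, $a_i\to c(H)$ and points $z_i\in\Fix_{a_i}(G^{s_i})\setminus V$. Passing to a subsequence, we may assume that $z_i\to z\notin V$. The orbits of $G^{s_i}$ through $z_i$ converge in the $C^1$-topology to the orbit of $H$ through $z$. The latter is therefore closed and contractible and has action $c(H)$. Thus $z\in V$, a contradiction.

The flow of $f$ fixes $V$ pointwise. Hence, for $z\in V$,
\[
\varphi_{G^s}^t(z)=\varphi_H^t(z)
\quad\text{and}\quad
G^s_t\big(\varphi_H^t(z)\big)=H_t\big(\varphi_H^t(z)\big)-s .
\]
It follows that $\Fix_a(G^s)\cap V=\Fix_{a+s}(H)\cap V$ for every $a$.

Now let $0\leq s\leq\epsilon$. By (S2), the number $a=c(G^s)$ satisfies $|a-c(H)|\leq\epsilon$. The set $\Fix_a(G^s)$ is non-empty by (S1) and lies in $V$ by \eqref{eq:inV}. Therefore $c(G^s)+s\in\Sp(H)$. The function $s\mapsto c(G^s)+s$ is continuous by (S2), and $\Sp(H)$ is nowhere dense. So this function is constant on $[0,\epsilon]$, and its value at $s=0$ is $c(H)$.
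\end{proof}

\subsection{Iterating the comparison}

The following rearrangement is the usual one in the study of homogenized spectral invariants; cf.\ \cite{EP1}.

\begin{lemma}
\label{lem:iterate}
If $H\sim G\#g$, where $g$ is autonomous, then $\zeta(H)\leq c(G)+\zeta(g)$.
\end{lemma}

\begin{proof}
In any group,
\[
(xy)^k=x\,(yxy^{-1})\,(y^2xy^{-2})\cdots(y^{k-1}xy^{-(k-1)})\,y^k .
\]
Let $\theta=\varphi_g^1$. By \eqref{eq:conj}, this identity gives
\[
H^{(k)}\sim G\,\#\,(G\circ\theta^{-1})\,\#\cdots\#\,(G\circ\theta^{-(k-1)})\,\#\,(kg).
\]
Hence $c(H^{(k)})\leq k\,c(G)+c(kg)$ by (S3) and (S4). Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deg}]
Assume that $\zeta(H)=c(H)$, and let $F$ be the maximum set of $H$. It is compact, and it is non-empty by (S1).

Let $f\colon M\to[0,1]$ be equal to one near $F$, and let $s>0$ be as in Proposition~\ref{prop:bump}. Since $H\sim G^s\#(sf)$, Lemma~\ref{lem:iterate} gives
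\[
c(H)=\zeta(H)\leq c(H)-s+s\,\zeta(f).
\]
Thus $\zeta(f)\geq1$ for every such $f$.

Now let $g\in C^\infty(M)$. Adding a constant, we may assume that $g>0$. For $0<\lambda<\min_Fg$, choose $f$ as above with support in $\{g>\lambda\}$. Then $g\geq\lambda f$, and so $\zeta(g)\geq\lambda\,\zeta(f)\geq\lambda$. Hence $\zeta(g)\geq\min_Fg$, i.e., $F$ is heavy.
\end{proof}

\section{Proof of Theorem \ref{thm:action}}
\label{sec:action}

\subsection{Outline of the proof}

Let $\sigma>\zeta(H)$, and suppose that $\Sp(H^{(k)})$ avoids a sufficiently wide window around $k\sigma$ for a long range of $k$. Then the maps of Proposition~\ref{prop:KS} identify the groups $\HF^{k\sigma}(H^{(k)})$ along an arithmetic progression in this range. Comparing nearby iterations across a gap in the spectrum is an idea of G\"urel \cite{Gu2}.

These maps raise the action at a rate close to $\zeta(H)$, whereas the window moves at the larger rate $\sigma$. The window therefore overtakes all homology lying above it, and we conclude that there was none to begin with. Finally, as in \cite{Sh,ShZ}, we apply the Smith inequality along the powers of $p$. It carries the vanishing down to $k=1$, where it means that $c(H)\leq\sigma$.

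\subsection{Floer homology above a moving gap}

\begin{prop}
\label{prop:gap}
Let $k,l,m$ be positive integers and let $\sigma,\alpha,\beta,\rho,D$ be real numbers such that
\begin{gather*}
c(H^{(l)})<\alpha<l\sigma,\qquad \beta>c(\bar H^{(l)}),\qquad \rho>\gamma(H),\\
D\geq l\sigma+\beta,\qquad m(l\sigma-\alpha)\geq k\rho .
\end{gather*}
Put $k_j=k+jl$ and assume that
\begin{equation}
\label{eq:gap}
\Sp(H^{(k_j)})\cap[k_j\sigma-D,\,k_j\sigma+D]=\emptyset\quad\text{for } j=0,\dots,m.
\end{equation}
Then $\HF^{(k\sigma,\infty)}(H^{(k)})=0$.
\end{prop}

\begin{proof}
Let $E_j=\HF^{k_j\sigma}(H^{(k_j)})$. By (F1), we must show that $r\colon E_0\to H_*(M)$ is an isomorphism.

Apply Proposition~\ref{prop:KS} to the Hamiltonians $H^{(k_j)}$ and $H^{(l)}$. Since $k_j\sigma+\alpha<k_{j+1}\sigma$, we obtain maps
\[
T_j=\iota\Phi\colon E_j\to E_{j+1},\qquad j=0,\dots,m-1,
\]
with $rT_j=r$.

\emph{Step 1: each $T_j$ is an isomorphism.} Put $d=l\sigma+\beta$. Then $0<\alpha+\beta<d\leq D$. Consider the sequence
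\[
\HF^{k_{j+1}\sigma-d}(H^{(k_{j+1})})
\xrightarrow{\ \Psi\ }E_j
\xrightarrow{\ T_j\ }E_{j+1}
\xrightarrow{\ \Psi\ }\HF^{k_j\sigma+d}(H^{(k_j)}).
\]
The composition of any two consecutive arrows is a map $\iota$, and it is an isomorphism by \eqref{eq:gap} and (F1). The first composition shows that $T_j$ is onto, and the second that it is one-to-one.

Consequently, the map
\[
T=T_{m-1}\cdots T_0=\iota\,\Phi^m\colon E_0\to E_m
\]
is an isomorphism, and $rT=r$. Note also that the choice of $m$ gives
\begin{equation}
\label{eq:overtake}
k\sigma+k\rho+m\alpha\leq k_m\sigma .
\end{equation}

\emph{Step 2: $r$ is one-to-one on $E_0$.} Let $z\in E_0$ with $r(z)=0$. By (S3) we have $\gamma(H^{(k)})\leq k\gamma(H)<k\rho$. So Corollary~\ref{cor:KS}(ii) shows that $z$ maps to zero in $\HF^{k\sigma+k\rho}(H^{(k)})$. Since $\Phi$ commutes with $\iota$, the class $\Phi^m(z)$ maps to zero in $\HF^{k\sigma+k\rho+m\alpha}(H^{(k_m)})$. By \eqref{eq:overtake} we get $T(z)=0$, and hence $z=0$.

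\emph{Step 3: $r$ is onto on $E_0$.} By (S5) and (S3),
\[
l\sigma>c(H^{(l)})\geq-c(\bar H^{(l)})\geq-l\,c(\bar H).
\]
Thus $c(H)=\gamma(H)-c(\bar H)<\rho+\sigma$. Together with (S3) and \eqref{eq:overtake}, this yields
\[
c(H^{(k_m)})\leq k\,c(H)+m\alpha<k_m\sigma .
\]
By Corollary~\ref{cor:KS}(i), the map $r$ is onto on $E_m$. As $T$ is an isomorphism with $rT=r$, the same holds on $E_0$.
\end{proof}

\subsection{Descent to the first iteration}

\begin{proof}[Proof of Theorem \ref{thm:action}]
Since $\sigma_0>\zeta(H)$, we can choose $l$ and $\alpha$ with
\[
c(H^{(l)})<\alpha<l\sigma_0 .
\]
Choose also $\beta>c(\bar H^{(l)})$ and $\rho>\gamma(H)$, and set
\[
D=l\,c(H)+\beta,\qquad C=p\left(1+l+\frac{l\rho}{l\sigma_0-\alpha}\right).
\]

Let $\sigma_0\leq\sigma<c(H)$ and $K\geq1$. Let $q$ be the power of $p$ with $K\leq q<pK$, and let $m=\lceil q\rho/(l\sigma_0-\alpha)\rceil$. The integers $q+jl$ with $0\leq j\leq m$ all lie in $[K,CK]$.

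Suppose that there is no orbit as in the theorem. Then all hypotheses of Proposition~\ref{prop:gap} hold with $k=q$. Therefore
\[
q\sigma\notin\Sp(H^{(q)})\quad\text{and}\quad\HF^{(q\sigma,\infty)}(H^{(q)})=0 .
\]
By homogeneity of the action, $q'\sigma\notin\Sp(H^{(q')})$ for every divisor $q'$ of $q$. We may thus apply (F4) to $H,H^{(p)},H^{(p^2)},\dots$ in turn, and we obtain
\[
\dim\HF^{(\sigma,\infty)}(H)\leq\dim\HF^{(q\sigma,\infty)}(H^{(q)})=0 .
\]
By (F1), the map $r\colon\HF^\sigma(H)\to H_*(M)$ is onto. Hence $c(H)\leq\sigma$, contrary to the choice of $\sigma$.

The last assertion of the theorem follows by taking $\sigma_0=\sigma$ and letting $K\to\infty$.
\end{proof}

\section{Proof of Corollary \ref{cor:main}}
\label{sec:cor}

\subsection{Sets that are not heavy}

Let $\pi\colon M'\to M$ be a connected finite covering. With the form $\pi^*\omega$, the manifold $M'$ is closed and symplectically aspherical. We say that $\pi$ \emph{displaces} a compact set $C\subset M$ if $\pi^{-1}(C)$ is a finite disjoint union of compact sets, each displaceable in $M'$. For instance, a displaceable set is displaced by the trivial covering.

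\begin{prop}
\label{prop:notheavy}
Let $X\subset M$ be compact. Assume that each connected component of $X$ is displaced by a covering whose degree is prime to $p$. Then $X$ is not heavy.
\end{prop}

\begin{proof}
We first note that, for a covering $\pi$ of degree prime to $p$,
\begin{equation}
\label{eq:cover}
c(G)\leq c(G\circ\pi)
\end{equation}
for all Hamiltonians $G$ on $M$. By (S2) it suffices to check this for non-degenerate $G$. Pull back regular Floer data from $M$ to $M'$. Floer cylinders between contractible orbits, and the disks defining the isomorphism of \cite{PSS}, lift uniquely once a lift of one asymptotic orbit is chosen. Hence the projection of orbits is an action-preserving chain map which induces $\pi_*\colon H_*(M')\to H_*(M)$. Since $\pi_*[M']=(\deg\pi)[M]$ is a non-zero multiple of $[M]$, inequality \eqref{eq:cover} follows.

Let $C$ be a component of $X$, displaced by $\pi$. The pieces of $\pi^{-1}(C)$ have pairwise disjoint compact displaceable neighborhoods $Y_1,\dots,Y_N$. Choose $f_C\colon M\to[0,1]$ equal to one on an open set $V_C\supset C$, with support so close to $C$ that $f_C\circ\pi$ is supported in $\bigcup Y_i$. By \eqref{eq:cover}, (S3) and (S6), we have $c(kf_C)\leq\sum e(Y_i)$ for all $k$. Hence $\zeta(f_C)\leq0$.

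In a compact Hausdorff space, a component is the intersection of the open and closed sets containing it. So each $C$ lies in an open and closed subset of $X$ contained in $V_C$. By compactness, $X$ is a finite disjoint union of compact sets $X_i$, each contained in some $V_{C_i}$. Choose functions $g_i\colon M\to[0,1]$ with pairwise disjoint supports, such that $g_i=1$ on $X_i$ and $g_i$ is supported in $V_{C_i}$. Then $g_i\leq f_{C_i}$, and \eqref{eq:disjoint} gives $\zeta(\sum g_i)\leq0$. As $\sum g_i=1$ on $X$, the set $X$ is not heavy.
\end{proof}

We will produce the finite coverings from infinite ones as follows.

\begin{lemma}
\label{lem:cover}
Let $\hat M\to M'\to M$ be connected coverings, with $\pi\colon M'\to M$ finite and regular. Suppose that a compact set $C\subset M$ lifts homeomorphically to a set $\hat C\subset\hat M$, and that $\hat C$ is displaced by a Hamiltonian isotopy generated by a function supported in a compact set $Q$. If $\hat M\to M'$ is injective on $Q$, then $\pi$ displaces $C$.
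\end{lemma}

\begin{proof}
Transport the Hamiltonian to the image of $Q$ in $M'$ and extend it by zero. Its flow displaces the image $C'$ of $\hat C$. The set $\pi^{-1}(C)$ is the disjoint union of the translates of $C'$ by deck transformations. These are symplectomorphisms, so every translate is displaceable.
\end{proof}

\subsection{The four cases}

Assume that the minimal periods of the contractible periodic points are bounded. Let $F_\pm$ be the heavy sets constructed in the proof of Theorem~\ref{thm:main}. We derive a contradiction in each case.

\medskip
\emph{Case} (a). One of the sets $F_\pm$ does not contain the exceptional component. By Proposition~\ref{prop:notheavy}, it is not heavy.

Points are displaceable, which covers totally disconnected sets. It remains to check that a compact set $X$ of upper box dimension less than $n$ is displaceable. Choose functions $h_1,\dots,h_d$ whose Hamiltonian vector fields span $TM$ at every point, and let $\theta_u$ be the time-one map of $\sum u_ih_i$. For a small ball $B\subset\R^d$ about the origin, the map
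\[
B\times M\to M\times M,\qquad (u,z)\mapsto(z,\theta_u(z)),
\]
is a submersion. The set $X\times X$ has Hausdorff dimension less than $2n$, so its preimage has Hausdorff dimension less than $2n+(d-2n)=d$. This preimage cannot project onto $B$. For any $u$ that it misses, $\theta_u$ displaces $X$.

\medskip
\emph{Case} (b). Points outside $Y$ have constant orbits of action zero. The sets $F_+$ and $F_-$ have different actions, so one of them lies in $Y$. It is displaceable and hence not heavy, by Proposition~\ref{prop:notheavy}.

A compactly supported Hamiltonian on $\R^{2n}$ can be viewed as a Hamiltonian with displaceable support on $\R^{2n}/L\Z^{2n}$ for large $L$. Periodic points that are not fixed lie in the support. Thus (b) implies the last assertion of the corollary.

\medskip
\emph{Case} (c). Let $C$ be a component of $\Fix(H)$ for which $W=W(C)$ is not coisotropic. As in case (a), it suffices to show that $C$ is displaced by a covering of degree prime to $p$.

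The subspace $W$ is spanned by the lattice $\Gamma_0=W\cap\Z^{2n}$, and we can write $\Z^{2n}=\Gamma_0\oplus\Gamma_1$. The fundamental group of a small connected neighborhood of $C$ maps into $\Gamma_0$. So $C$ lifts homeomorphically to a set $\hat C$ in $\hat M=\R^{2n}/\Gamma_0$.

Pick $v\in W^\omega\setminus W$. The linear function $-\omega(v,\cdot)$ vanishes on $W$ and thus descends to $\hat M$, where it generates the translations by $tv$. Since $v\notin W$, these displace $\hat C$ for large $t$. After cutting off the function away from the trace of $\hat C$, we may assume that it has compact support $Q$. For all large $N$, the set $Q$ injects into
\[
M'=\R^{2n}/(\Gamma_0\oplus N\Gamma_1).
\]
Take $N$ prime to $p$. The degree of $M'\to M$ is a power of $N$, and this covering displaces $C$ by Lemma~\ref{lem:cover}.

\medskip
\emph{Case} (d). By a theorem of McDuff \cite{Mc}, a complete simply connected K\"ahler manifold of non-positive sectional curvature is symplectomorphic to the standard $\R^{2n}$. So every compact subset of the universal cover $\hat M$ is displaced by the flow of a compactly supported Hamiltonian.

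As in the proof of Proposition~\ref{prop:notheavy}, the set $\Fix(H)$ is a finite disjoint union of compact sets $X_i$, each lying in an open set whose loops are contractible in $M$. Each $X_i$ lifts homeomorphically to $\hat M$. Choose displacing Hamiltonians for these lifts, all supported in one compact set $Q$. Only finitely many deck transformations $g\neq1$ satisfy $gQ\cap Q\neq\emptyset$. By residual finiteness, some normal subgroup of finite index in $\pi_1(M)$ contains none of them. By Lemma~\ref{lem:cover}, the corresponding covering displaces every $X_i$, and hence every component of $\Fix(H)$.

This covering does not depend on $p$, and Theorem~\ref{thm:main} holds for every odd prime. Choose $p$ not dividing its degree. Then $F_+$ is not heavy by Proposition~\ref{prop:notheavy}. This contradiction completes the proof of Corollary~\ref{cor:main}. \qed

\begin{thebibliography}{BSWX}

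\bibitem[AS]{AS} M.S. Atallah, E. Shelukhin,
Hamiltonian no-torsion,
\emph{Geom. Topol.}, \textbf{27} (2023), 2833--2897.

\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins, G. Xu,
Quantum Steenrod powers and Hamiltonian maps,
Preprint 2026, arXiv:2607.25960.

\bibitem[EP1]{EP1} M. Entov, L. Polterovich,
Quasi-states and symplectic intersections,
\emph{Comment. Math. Helv.}, \textbf{81} (2006), 75--99.

\bibitem[EP2]{EP2} M. Entov, L. Polterovich,
Rigid subsets of symplectic manifolds,
\emph{Compos. Math.}, \textbf{145} (2009), 773--826.

\bibitem[FH]{FH} J. Franks, M. Handel,
Periodic points of Hamiltonian surface diffeomorphisms,
\emph{Geom. Topol.}, \textbf{7} (2003), 713--756.

\bibitem[FGS]{FGS} U. Frauenfelder, V.L. Ginzburg, F. Schlenk,
Energy capacity inequalities via an action selector,
in \emph{Geometry, Spectral Theory, Groups, and Dynamics},
Contemp. Math., \textbf{387} (2005), 129--152.

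\bibitem[FS]{FS} U. Frauenfelder, F. Schlenk,
Hamiltonian dynamics on convex symplectic manifolds,
\emph{Israel J. Math.}, \textbf{159} (2007), 1--56.

\bibitem[Gi]{Gi} V.L. Ginzburg,
The Conley conjecture,
\emph{Ann. of Math.}, \textbf{172} (2010), 1127--1180.

\bibitem[GG1]{GG1} V.L. Ginzburg, B.Z. G\"urel,
Action and index spectra and periodic orbits in Hamiltonian dynamics,
\emph{Geom. Topol.}, \textbf{13} (2009), 2745--2805.

\bibitem[GG2]{GG2} V.L. Ginzburg, B.Z. G\"urel,
Conley conjecture for negative monotone symplectic manifolds,
\emph{Int. Math. Res. Not.} (2012), 1748--1767.

\bibitem[GG3]{GG3} V.L. Ginzburg, B.Z. G\"urel,
Conley conjecture revisited,
\emph{Int. Math. Res. Not.} (2019), 761--798.

\bibitem[G\"u1]{Gu1} B.Z. G\"urel,
Totally non-coisotropic displacement and its applications to Hamiltonian dynamics,
\emph{Commun. Contemp. Math.}, \textbf{10} (2008), 1103--1128.

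\bibitem[G\"u2]{Gu2} B.Z. G\"urel,
On non-contractible periodic orbits of Hamiltonian diffeomorphisms,
\emph{Bull. Lond. Math. Soc.}, \textbf{45} (2013), 1227--1234.

\bibitem[He1]{He1} D. Hein,
The Conley conjecture for the cotangent bundle,
\emph{Arch. Math.}, \textbf{96} (2011), 85--100; arXiv:1006.0372.

\bibitem[He2]{He2} D. Hein,
The Conley conjecture for irrational symplectic manifolds,
\emph{J. Symplectic Geom.}, \textbf{10} (2012), 183--202.

\bibitem[Hi]{Hi} N. Hingston,
Subharmonic solutions of Hamiltonian equations on tori,
\emph{Ann. of Math.}, \textbf{170} (2009), 529--560.

\bibitem[KS]{KS} A. Kislev, E. Shelukhin,
Bounds on spectral norms and barcodes,
\emph{Geom. Topol.}, \textbf{25} (2021), 3257--3350.

\bibitem[LC]{LC} P. Le Calvez,
Periodic orbits of Hamiltonian homeomorphisms of surfaces,
\emph{Duke Math. J.}, \textbf{133} (2006), 125--184.

\bibitem[Mc]{Mc} D. McDuff,
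The symplectic structure of K\"ahler manifolds of nonpositive curvature,
\emph{J. Differential Geom.}, \textbf{28} (1988), 467--475.

\bibitem[PSS]{PSS} S. Piunikhin, D. Salamon, M. Schwarz,
Symplectic Floer--Donaldson theory and quantum cohomology,
in \emph{Contact and Symplectic Geometry}, Cambridge University Press (1996), 171--200.

\bibitem[SZ]{SZ} D. Salamon, E. Zehnder,
Morse theory for periodic solutions of Hamiltonian systems and the Maslov index,
\emph{Comm. Pure Appl. Math.}, \textbf{45} (1992), 1303--1360.

\bibitem[Sc]{Sc} M. Schwarz,
On the action spectrum for closed symplectically aspherical manifolds,
\emph{Pacific J. Math.}, \textbf{193} (2000), 419--461.

\bibitem[Sh]{Sh} E. Shelukhin,
On the Hofer--Zehnder conjecture,
\emph{Ann. of Math.}, \textbf{195} (2022), 775--839.

\bibitem[ShZ]{ShZ} E. Shelukhin, J. Zhao,
The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology,
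\emph{J. Symplectic Geom.}, \textbf{19} (2021), 1101--1188; arXiv:1905.03666.

\bibitem[Vi]{Vi} C. Viterbo,
Symplectic topology as the geometry of generating functions,
\emph{Math. Ann.}, \textbf{292} (1992), 685--710.

\bibitem[Ze]{Ze} E. Zehnder,
Remarks on periodic solutions on hypersurfaces,
in \emph{Periodic Solutions of Hamiltonian Systems and Related Topics}, Reidel, Dordrecht (1987), 267--279.

\end{thebibliography}

\end{document}
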